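\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\KS}{KS}
\newcommand{\HH}{\mathrm H}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Quad}{\mathrm{Quad}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\To}{\longrightarrow}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Kbar}{\overline{K}}
\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
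\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\RC}{\mathcal{RC}^+}
\newcommand{\ucA}{\mathscr A}
\newcommand{\ucC}{\mathscr C}
\newcommand{\ucM}{\mathscr M}
\newcommand{\ucU}{\mathscr U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfq}{\mathsf q}

\title[Abelian fourfolds in characteristic two]{Rationality of the
moduli of abelian fourfolds in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $\cA_4$ of principally polarised abelian
fourfolds is rational over every field of characteristic two. More
precisely, it is birational to the quotient by $\GL_4(\FF_2)$ of the
space of quadratic forms in four variables, and that space is itself
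birational to the Igusa variety. As an application, we show that any
finite collection of reductions can be prescribed for a principally
polarised abelian fourfold over a global field of characteristic two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
The moduli space $\cA_g$ of principally polarised abelian varieties
(ppavs) is rational over $\CC$ for $g\le 3$. Whether $\cA_4$ is rational
has been an open problem since Clemens proved it unirational in 1983.
We solve this problem in characteristic two, and draw a consequence for
abelian varieties over function fields.

\subsection{Prescribing reductions}
If the general ppav of a given dimension can be written in terms of free
parameters, then local conditions at several places can be met at once
by approximating those parameters. In dimension four and characteristic
two this leads to the following.

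\begin{theorem}\label{thm:reductions}
Let $E$ be a global field of characteristic $2$ and $S$ a finite set of
places of $E$. Suppose given, for each $\fp\in S$, a ppav $A_\fp$ of
dimension $4$ over the residue field $\FF_\fp$. Then some ppav over $E$
has good reduction isomorphic to $A_\fp$ at every $\fp\in S$.
\end{theorem}

The corresponding statement for threefolds over $\QQ$ is due to Loughran
and Sankaran \cite[Thm.~1.1]{LS}.

\subsection{Rationality of the moduli space}
The geometric fact behind Theorem~\ref{thm:reductions} is our main
result.

\begin{theorem}\label{thm:rational}
The coarse moduli space $\cA_4$ is rational over $\FF_2$, and hence over
every field of characteristic $2$.
\end{theorem}

To our knowledge, no $\cA_g$ with $g\ge4$ was previously known to be
rational over any field. We obtain Theorem~\ref{thm:rational} from an
explicit model. Let $\Ig_4$ be the Igusa variety over $\FF_2$: this is
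the coarse moduli space of ordinary ppavs $A$ of dimension $4$ with a
basis of the \'etale quotient $A[2]^{\et}$. Let $\Quad\cong\AA^{10}$ be
the space of quadratic forms in four variables. The finite group
$\GL_4(\FF_2)$ acts on both.

\begin{theorem}\label{thm:igusa}
There is a $\GL_4(\FF_2)$-equivariant birational map between $\Ig_4$ and
$\Quad$ over $\FF_2$. In particular $\cA_4$ is birational to
$\Quad/\GL_4(\FF_2)$.
\end{theorem}

\subsection{Cubic threefolds}
In characteristic zero, Donagi \cite{Don} identified $\cA_4$
birationally with a cover of degree $528$ of the moduli space of cubic
threefolds. We determine the part of this cover that reduces to $\cA_4$
modulo $2$.

A general cubic threefold in characteristic $2$ has a distinguished
affine chart, on which its equation has sixteen critical points. We show
that these points correspond to sixteen of the $528$ sheets. They form
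an affine space over $\FF_2$, and the critical values form a quadratic
function on that space which determines the cubic. This is where the
quadratic forms come from. It remains to prove that the abelian fourfold
on one of these sheets has good reduction, and that its reduction is
generic. We do this using the Kummer classes of its $2$-torsion.

\subsection{Questions}
The distinguished chart is special to characteristic two, and our
argument does not decide rationality in any other characteristic.

\begin{question}
Is $\cA_4$ rational over $\CC$, or in odd characteristic?
\end{question}

The map of Theorem~\ref{thm:igusa} is constructed by way of
characteristic zero.

\begin{question}
Can the quadratic form attached to a general point of $\Ig_4$ be read
off directly from the abelian variety?
\end{question}

\subsection*{Conventions}
We write $\ucA_g$, $\ucM_g$ and $\ucC$ for the moduli stacks over $\ZZ$
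of ppavs, of smooth curves and of smooth cubic threefolds. The coarse
spaces of $\ucA_g$ and $\ucC$ over a given base are $\cA_g$ and $\cC$.
The Jacobian of a curve $D$ is $JD$. Throughout,
$H=\GL_4(\FF_2)$, and $G=\FF_2^4\rtimes H$ is the affine group.

\section{Background on moduli}\label{sec:background}

We recall the earlier results on rationality, and then the facts about
Prym varieties and ordinary abelian schemes that the proof requires.

\subsection{Earlier rationality results}\label{subsec:known}
A survey of the situation over $\CC$ can be found in \cite{HS}.

\subsubsection{$g=2$}
Rationality holds in all characteristics, by Igusa \cite{Igu}.

\subsubsection{$g=3$}
Rationality over $\CC$ is a theorem of Katsylo \cite{Kats}. In
characteristic $2$, Wall's normal form for ordinary plane quartics
\cite{Wal} presents $\cA_3$ birationally as a quotient by
$\GL_3(\FF_2)$: see \cite{NR,MR}. Theorem~\ref{thm:igusa} is an analogue
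of that description, in a dimension where the general ppav is no longer
a Jacobian.

\subsubsection{$g=4$}
Unirationality was proved over $\CC$ by Clemens \cite{Cle}, and over
$\QQ$ by Loughran and Sankaran \cite{LS}.

\subsection{Generic points in characteristic two}\label{subsec:generic}
The stacks $\ucA_4$ and $\ucC$ are smooth separated Deligne--Mumford
stacks over $\ZZ$, with geometrically irreducible fibres of dimension
$10$ (see \cite{FC,Ben}). In every characteristic a general cubic
threefold has no automorphisms \cite{Poo2}. The same holds for a general
curve of genus $4$ \cite{Poo1}, so a general ppav of dimension $4$ has
automorphism group $\{\pm1\}$.

Near the generic point of its fibre at $2$, the stack $\ucC$ is
therefore a smooth algebraic space over $\ZZ$, and $\ucA_4$ is a
$\ZZ/2\ZZ$-gerbe over such a space. The local rings of the coarse spaces
at these points are discrete valuation rings
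\[
\cO_{\cC}\subset\QQ(\cC),\qquad \cO_{\cA}\subset\QQ(\cA_4),
\]
with uniformiser $2$ and residue fields $\FF_2(\cC)$ and
$\FF_2(\cA_4)$.

\subsection{Prym varieties and cubic threefolds}\label{subsec:donagi}
Here the ground field is algebraically closed of characteristic $0$.
For a curve $D$ and a non-zero $\eta\in JD[2]$, let $P(D,\eta)$ be the
Prym variety of the associated double cover. Pull-back to the cover
induces a canonical isomorphism
\begin{equation}\label{eqn:mumford}
\eta^\perp/\langle\eta\rangle\cong P(D,\eta)[2]
\end{equation}
which respects the Weil pairings (\cite{Mum2}, \cite[\S1.2]{Don}).

Let $X$ be a general cubic threefold and $\ell\subset X$ a general line.
Projection from $\ell$ is a conic bundle whose discriminant is a smooth
plane quintic $Q$. The components of the singular conics define a
non-zero class $\sigma\in JQ[2]$, and $P(Q,\sigma)$ is the intermediate
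Jacobian $JX$. The function
\[
\pi(\nu)=h^0(\cO_Q(1)\otimes\nu)+h^0(\cO_Q(1))\pmod 2
\]
is a quadratic form on $JQ[2]$ whose polar form is the Weil pairing. Its
Arf invariant is $1$, because the theta characteristic $\cO_Q(1)$ is odd
\cite{Mum1}. One has $\pi(\sigma)=0$, so $\pi$ descends to
$JX[2]=\sigma^\perp/\langle\sigma\rangle$, and the result is independent
of $\ell$ (see \cite{Don}). A point $\delta\in JX[2]$ is called
\emph{even} if $\pi(\delta)=1$. Let $\RC$ be the moduli space of pairs
$(X,\delta)$ with $\delta$ even.

\begin{theorem}[{Donagi \cite[\S5.1, Thms.~5.1--5.3]{Don}}]
\label{thm:donagi}
Let $\delta\in JX[2]$ be even and let $\nu\in\sigma^\perp$ be a lift of
$\delta$. Then $P(Q,\nu)$ is the Jacobian of a smooth curve $C$ of genus
$5$. If $\mu\in JC[2]$ is the image of $\sigma$ under
\eqref{eqn:mumford}, then $P(C,\mu)$ depends only on $(X,\delta)$. The
resulting map $\RC\dashrightarrow\cA_4$ is birational.
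\end{theorem}

The theorem is stated in \cite{Don} over $\CC$. The construction is
algebraic and so commutes with all automorphisms of $\CC$. Hence the
birational map is defined over $\QQ$.

\subsection{Ordinary abelian schemes}\label{subsec:ordinary}
Let $R$ be a strictly henselian discrete valuation ring with uniformiser
$2$ and fraction field $K$. Assume that its residue field $k$ is the
separable closure of a finitely generated field, and put
$\Omega_k=\Omega^1_{k/\FF_2}$.

For a principally polarised abelian scheme $B$ over $R$, put
$M(B)=\Hom_R(\mu_2,B)$. Evaluation at $-1$ makes this a subgroup of
$B(K)[2]$. It is isotropic for the Weil pairing, and its dual
$M(B)^\vee$ is $B[2]^{\et}$. An element $\alpha\in M(B)^\vee$ defines a
homomorphism $B[2]_{\kbar}\to\GG_{\mathrm m}$, and pulling back $dt/t$
gives an invariant differential $\omega_\alpha$ on $B_{\kbar}$.

Suppose that $B=JD$ for a smooth proper curve $D$ over $R$. Then
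$M(B)=\HH^1_{\et}(D,\ZZ/2\ZZ)$ by \cite[III.4.16]{Mil}. Thus $M(B)$
consists of the classes of those double covers of $D_{\Kbar}$ that come
from \'etale covers of $D$. Moreover $\alpha\mapsto\omega_\alpha$
identifies $M(B)^\vee$ with the space of regular differentials on
$D_{\kbar}$ fixed by the Cartier operator $\Car$, and an $\FF_2$-basis
of this space is linearly independent over $\kbar$ \cite{Ser}.

Now let $B$ be \emph{ordinary}, meaning that $B_k$ is. Writing
$M=M(B)$, we have the connected-\'etale sequence
\[
0\To M\otimes\mu_2\To B[2]\To M^\vee\To 0.
\]
For $\alpha,\beta\in M^\vee$, push out the fibre over $\alpha$ along
$\beta$. The result is a $\mu_2$-torsor over $R$, with a Kummer class
$\epsilon_B(\alpha,\beta)\in R^\times/R^{\times2}$. This group injects
into $K^\times/K^{\times2}$, so $\epsilon_B$ is determined by the
symplectic Galois module $B(\Kbar)[2]$ and its subgroup $M$. Reducing
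modulo $2$, we get a biadditive map
\[
\Theta_B\colon M^\vee\times M^\vee\To\Omega_k,\qquad
\Theta_B(\alpha,\beta)=d\log\overline{\epsilon_B(\alpha,\beta)},
\]
which depends only on $B_k$.

\begin{lemma}\label{lem:theta}
Let $B$ be ordinary.
\begin{enumerate}
\item The dimension of the $k$-span of the values of $\Theta_B$ is at
  most the transcendence degree of the field of moduli of $B_k$.
\item If $B_{\kbar}$ is a product of two non-zero ppavs, then
  $M^\vee=N'\oplus N''$ with $N',N''\ne0$ and $\Theta_B(N',N'')=0$.
\item If $B=JD$, then
  $\Theta_B(\alpha,\beta)=\KS(\omega_\alpha\omega_\beta)$, where
  $\KS\colon\HH^0(D_k,\Omega^{\otimes2})\to\Omega_k$ is the dual of the
  Kodaira--Spencer map of $D_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a level $3$ structure on $B_k$. The residue field of the
corresponding point of the fine moduli scheme is a subfield of $k$,
finite over the field of moduli. Let $k_1$ be its separable closure in
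$k$. Then $B_k$ descends to $k_1$, and so do its Kummer classes. The
values of $\Theta_B$ thus come from $\Omega_{k_1}$, which proves (1).

A decomposition of $B_{\kbar}$ is defined over $k$, as $k$ is separably
closed. It splits the connected-\'etale sequence of $B_k[2]$ into a
direct sum of two sequences, which proves (2).

For (3), spread out $D_k$ and the Kummer classes over a smooth
irreducible $\overline{\FF}_2$-variety whose function field has
separable closure $k$. In the completion at a closed point, the Kummer
classes agree up to squares with the Serre--Tate parameters. By
\cite[Main Thm.~3.7.1]{Katz}, the logarithmic differentials of these
parameters are the images of the $\omega_\alpha\otimes\omega_\beta$
under the Kodaira--Spencer map of the abelian scheme. For a Jacobian,
that map is multiplication of differentials followed by $\KS$. So the
asserted equality of $1$-forms holds in the completion, and therefore
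on the whole variety.
\end{proof}

The next lemma carries $\Theta$ over to Prym varieties. It uses only the
theory of Prym varieties in characteristic zero.

\begin{lemma}\label{lem:prym}
Let $D$ be a smooth proper curve over $R$ with $JD$ ordinary. Let
$\eta\in M=M(JD)$ be non-zero, with annihilator $N\subset M^\vee$.
Assume that $\Theta_{JD}(\alpha,N)\ne0$ for every non-zero
$\alpha\in N$. Then $P(D_{\Kbar},\eta)$ is the geometric generic fibre
of an ordinary principally polarised abelian scheme $P$ over $R$.
Under \eqref{eqn:mumford} we have
\[
M(P)=M/\langle\eta\rangle,\qquad M(P)^\vee=N,\qquad
\Theta_P=\Theta_{JD}|_{N\times N}.
\]
\end{lemma}
\begin{proof}
The class $\eta$ gives an \'etale double cover $\widetilde D\to D$ over
$R$. The Prym variety of its generic fibre is an abelian subvariety of
$J\widetilde D_K$, so it has good reduction by the
N\'eron--Ogg--Shafarevich criterion \cite[\S7.4, Thm.~5]{BLR}. Let $P$
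be its N\'eron model. The principal polarisation extends to $P$.

The isomorphism \eqref{eqn:mumford} is Galois equivariant. It exhibits
$P(\Kbar)[2]$ as an extension of the trivial module $N$ by the trivial
module $M/\langle\eta\rangle$, with class $\epsilon_{JD}|_{N\times N}$.
A Galois invariant element lying over $\alpha\in N$ forces
$\epsilon_{JD}(\alpha,N)=1$, and hence $\alpha=0$ by our assumption.
Thus $P(K)[2]=M/\langle\eta\rangle$.

Every composition factor of $P(\Kbar)[2]$ has order $2$. Taking
schematic closures, we see that $P[2]^0$ is an iterated extension of
connected finite flat group schemes of order $2$. Since $2$ is a
uniformiser of $R$, the only such group scheme is $\mu_2$ \cite{TO}.
The Cartier dual of $P[2]^0$ is therefore \'etale, so $P$ is ordinary.
Now $M(P)$ is contained in $P(K)[2]$, and both have dimension $\dim P_K$.
Hence $M(P)=M/\langle\eta\rangle$, and the other assertions follow.
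\end{proof}

\section{Rationality results}\label{sec:rationality}

\subsection{A normal form for cubic threefolds}\label{subsec:normal}
Let $W$ be the $11$-dimensional $\FF_2$-vector space of cubic forms
\begin{equation}\label{eqn:normal}
\sum_{1\le i<j\le4}q_{ij}\,x_ix_j(x_0+x_i+x_j)
+\sum_{i=1}^4q_{ii}\,x_0x_i^2+q_0\,x_0^3.
\end{equation}
We put $q_{ji}=q_{ij}$, and write $\sfq$ for the alternating $4\times4$
matrix with off-diagonal entries $q_{ij}$.

In characteristic $2$ the exterior algebra is the quotient of the
symmetric algebra by the squares of linear forms. A cubic form $F$ in
five variables therefore has an image $[F]$ in the third exterior power,
obtained by keeping the squarefree monomials. We call $F$
\emph{admissible} if the following two conditions hold.
\begin{itemize}
\item The alternating pairing $(m,m')\mapsto[F]\wedge m\wedge m'$ on
  linear forms has rank $4$.
\item If $x_0$ spans the kernel of this pairing, the surface $F=x_0=0$
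  is smooth.
\end{itemize}
Admissibility is an open condition. For admissible $F$, let $\Sigma$ be
the set of critical points of the function $F/x_0^3$ on the affine space
$x_0\neq0$.

\begin{lemma}\label{lem:normal}
Work over a separably closed field of characteristic $2$.
\begin{enumerate}
\item A form \eqref{eqn:normal} with $\Pf(\sfq)\ne0$ is admissible, and
  $\Sigma=\FF_2^4$ in the chart $x_0=1$.
\item Every admissible form can be written as \eqref{eqn:normal}, with
  $\Pf(\sfq)\neq0$, in suitable coordinates. These \emph{normal
  coordinates} are unique up to scalars and the action of $G$.
\item The space $W$ is stable under $G$, which acts faithfully on
  $\PP(W)$. The chart $q_0=1$ of $\PP(W)$ is $H$-equivariantly
  isomorphic to $\Quad$.
\end{enumerate}
\end{lemma}
\begin{proof}
A form $F$ satisfies $[F]\wedge x_0=0$ if and only if, in the affine
coordinates $y_i=x_i/x_0$, the function $F/x_0^3$ has the shape
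\[
\sum_{i<j}q_{ij}y_iy_j+\sum_{i,j}a_{ij}y_iy_j^2+\sum_iq_{ii}y_i^2
+\sum_il_iy_i+q_0.
\]
Such a form is admissible exactly when both $\sfq$ and $\sfa=(a_{ij})$
are invertible. Writing $y^{(2)}=(y_1^2,\dots,y_4^2)$, the critical
locus is given by
\begin{equation}\label{eqn:critical}
\sfq y+\sfa y^{(2)}+l=0.
\end{equation}
It contains $\FF_2^4$ if and only if $l=0$ and $\sfa=\sfq$, that is, if
and only if $F$ has the form \eqref{eqn:normal}. This proves (1), and
shows that $W$ is $G$-stable.

If $F$ is admissible, then \eqref{eqn:critical} defines a finite scheme
of degree $16$ because $\sfa$ is invertible, and this scheme is \'etale
because $\sfq$ is invertible. So $\Sigma$ consists of sixteen rational
points. They form a coset of the group of fixed vectors of the
Frobenius-semilinear map $y\mapsto\sfq^{-1}\sfa y^{(2)}$. Fixed vectors
that are independent over $\FF_2$ are independent over the ground field,
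as one sees by applying the map to a shortest relation. An affine change
of coordinates therefore carries $\Sigma$ to $\FF_2^4$, and this puts
$F$ in the form \eqref{eqn:normal}. The hyperplane $x_0=0$ and the set
$\Sigma$ are intrinsic, and an affine map preserving $\FF_2^4$ lies in
$G$. This proves (2).

Finally, the restriction of \eqref{eqn:normal} to $\FF_2^4$ is the
function $\sum_{i\le j}q_{ij}y_iy_j+q_0$. Thus $W$ is $G$-equivariantly
isomorphic to the space of functions of degree at most $2$ on
$\FF_2^4$, and (3) follows.
\end{proof}

We fix the following notation for the rest of this section. Let
\begin{equation}\label{eqn:cubic}
F=au^2+buv+cv^2+du+ev+f,
\end{equation}
where $a,b,c$ are linear, $d,e$ are quadratic and $f$ is cubic in
$x,y,z$, and all the coefficients are independent indeterminates
$t=(t_1,\dots,t_{31})$. Then $X=\{F=0\}$ is the generic cubic threefold
containing the line $\ell=\{x=y=z=0\}$.

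Let $R$ be the strict henselisation of $\ZZ[t]_{(2)}$, with fraction
field $K$. Its residue field $k$ is a separable closure of $\FF_2(t)$,
and the group $\Gamma=\Gal(k/\FF_2(t))$ acts on $R$ over $\ZZ[t]$. The
moduli point of $X$ gives a local inclusion $\cO_{\cC}\subset R$, and
hence an inclusion of $\kappa=\FF_2(\cC)$ in $\FF_2(t)$. Let
$\kappa^{\sep}$ be the separable closure of $\kappa$ in $k$.

The form $F$ is admissible over $k$. Choose normal coordinates
$x_0,\dots,x_4$ for it, and let $w\in\PP(W)(k)$ be its normal form.

\begin{lemma}\label{lem:galois}
The extension $k/\kappa$ is separable and
$\Gamma\to\Gal(\kappa^{\sep}/\kappa)$ is surjective. The point $w$ is
the generic point of $\PP(W)$, and $\kappa=\FF_2(w)^G$. The group
$\Gamma$ acts on $\Sigma=\FF_2^4$ through all of $G$, and the stabiliser
of the origin has fixed field $\FF_2(w)^H$ in $\kappa^{\sep}$.
\end{lemma}
\begin{proof}
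The geometric generic fibre of $\AA^{31}\dashrightarrow\cC$ is a torsor,
under a smooth connected group, over the Fano surface of lines of the
generic cubic. This surface is smooth and connected in every
characteristic \cite[\S1]{AK}. Hence $\FF_2(t)/\kappa$ is a regular
extension, which gives the first sentence.

Applying Lemma~\ref{lem:normal} to the generic cubic over
$\kappa^{\sep}$, we see that $\FF_2(w)\subset\kappa^{\sep}$ and that
every conjugate of $w$ over $\kappa$ lies in $Gw$. On the other hand $w$
determines $X_k$, so $\kappa\subset\FF_2(w)$. Comparing transcendence
degrees shows that $w$ is generic. The map $\PP(W)\dashrightarrow\cC$ is
$G$-invariant, so $\kappa\subset\FF_2(w)^G$, and equality holds because
$[\FF_2(w):\kappa]\le|G|$. An element of $\Gamma$ changes $w$ and the
normal coordinates by the same element of $G$, which gives the last
sentence.
\end{proof}

\subsection{The discriminant quintic}\label{subsec:quintic}
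The discriminant of the projection of $X$ from $\ell$ is the curve
$Q\subset\PP^2_R$ defined by $4acf+bde-ae^2-cd^2-b^2f$. Its special
fibre $Q_k$ is defined by
\[
\Delta=ae^2+bde+cd^2+b^2f.
\]
Adjunction identifies regular differentials on $Q_k$ with quadratic
forms in $x,y,z$, and quadratic differentials with quartic forms. Put
$M=M(JQ)$. These conic bundles were studied in characteristic $2$ by
Ciurca \cite{Ciu}; for the generic one, the facts we need can be checked
directly.

\begin{lemma}\label{lem:quintic}
The curve $Q$ is smooth over $R$, the forms $b,d,e$ have no common zero
in $\PP^2_{\kbar}$, and $\sigma\in M$. The kernel of $\KS$ on quartic
forms is spanned by $\partial_x\Delta$, $\partial_y\Delta$ and
$\partial_z\Delta$.
\end{lemma}
\begin{proof}
For smoothness it suffices to find one smooth specialisation of
$\Delta$. Take $(a,b,c)=(x,y,z)$, and take $d,e$ with no common zero on
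the line $y=0$. On this line $\partial_x\Delta=e^2$ and
$\partial_z\Delta=d^2$, so it contains no singular point. A singularity
at a given point off the line imposes three independent affine-linear
conditions on $f$. A general $f$ therefore gives a smooth curve. A
common zero of $b,d,e$ would be a singular point of $Q_k$, so there is
none.

It follows that $Q$ is covered by the three open sets on which
$b^2-4ac$, $d^2-4af$ and $e^2-4cf$ respectively are invertible. On the
first, each singular conic is the cone over the two distinct points
$au^2+buv+cv^2=0$, and similarly on the others. The components of the
singular conics thus form an \'etale double cover of $Q$ over $R$, so
$\sigma\in M$.

Differentiating $\Delta$ with respect to the $t_i$ gives a spanning set
for the degree $5$ part of the ideal $(b,d,e)^2$. This is the space of
all quintics. Indeed, modulo $b$ the binary forms $d,e$ are coprime, so
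$(d,e)^2$ contains every binary quintic and $(d,e)$ contains every
binary quartic. The image of the Kodaira--Spencer map is therefore the
image of $\HH^0(Q_k,\cO(5))\to\HH^1(Q_k,T_{Q_k})$. By the normal
sequence and Serre duality, its annihilator is the image of
\[
\HH^0(Q_k,\Omega^1_{\PP^2}(2)|_{Q_k})\To\HH^0(Q_k,\Omega^{\otimes2}).
\]
By the Euler sequence the source is spanned by $y\,dz-z\,dy$ and its two
cyclic permutations. Under adjunction these map to the three partial
derivatives of $\Delta$.
\end{proof}

We compare forms on $\PP^4$ with forms on $\PP^2$ by means of the ring
homomorphism
\[
\psi\colon k[u,v,x,y,z]\To k[x,y,z],\qquad
(u,v,x,y,z)\longmapsto(e,d,bx,by,bz).
\]
Geometrically, it sends a point of $Q_k$ to the node of its conic. It is
injective on linear forms, because $d$ and $e$ are coprime modulo $b$.

\begin{lemma}\label{lem:cartier}
After multiplying the normal coordinates by a common scalar, the
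differentials $\psi(x_0),\dots,\psi(x_4)$ are fixed by the Cartier
operator, and the space $\Phi=\bigoplus_{i=0}^4\FF_2x_i$ is stable under
$\Gamma$.
\end{lemma}
\begin{proof}
For a linear form $m$ over $\kbar$, lift $m$ and $F$ to the Witt vectors
of $\kbar$ and put
\[
T(m)=\tfrac12\,\partial_u\partial_v\partial_x\partial_y\partial_z(mF^2)
\pmod 2.
\]
(Expressions of this kind appear in the criterion for
quasi-$F$-splitting in \cite{KTY}.) Derivations kill squares modulo $2$
and $m$ is linear, so the division by $2$ is possible. For the same
reason, and since $F^2$ is well defined modulo $4$, the result is
independent of the lifts. The same formula makes sense for any five
constant vector fields, and is multilinear in them. If two of them equal
$\partial$ then it gives zero, because
\[
\tfrac12\,\partial^2(mF^2)\equiv m(\partial F)^2\pmod 2
\]
is killed by the other three. The formula is therefore alternating, and
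a linear change of coordinates only multiplies $T$ by a non-zero
constant.

We first compute $T$ from \eqref{eqn:cubic}. Put
$\nabla=\partial_x\partial_y\partial_z$. In the expansion of $F^2$, the
squares of the six terms of \eqref{eqn:cubic} contribute multiples of
$4$. The cross terms give, for $m$ a linear form in $x,y,z$,
\begin{align*}
T(m)&=\nabla(mab)\,u^2+\nabla(mbc)\,v^2+\nabla\big(m(bf+de)\big),\\
T(u)&=\nabla(ae+bd)\,u^2+\nabla(ce)\,v^2+\nabla(ef),
\end{align*}
and symmetrically for $T(v)$. In particular $T$ is defined over
$\FF_2(t)$. Since $\nabla$ is linear over squares, we also have
\begin{align*}
\nabla(bm\Delta)&=\nabla(mab)\,e^2+\nabla(mbc)\,d^2
  +\nabla\big(m(bf+de)\big)\,b^2,\\
\nabla(e\Delta)&=\nabla(ae+bd)\,e^2+\nabla(ce)\,d^2+\nabla(ef)\,b^2.
\end{align*}
The Cartier operator of the plane curve $Q_{\kbar}$ is given by
$(\Car h)^2=\nabla(h\Delta)$, by \cite[Thm.~1.1]{SV}. Comparing the two
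displays, we find that
\begin{equation}\label{eqn:cartier}
(\Car\psi(m))^2=\psi(T(m))
\end{equation}
for every linear form $m$ on $\PP^4$.

Now we compute the corresponding operator $T'$ in normal coordinates.
Write \eqref{eqn:normal} as
\[
x_0\sum_{1\le i<j\le4}q_{ij}x_ix_j+\sum_{i=0}^4x_ig_i,
\]
where each $g_i$ is a combination of squares. For $i\ge1$ we have
$g_i=\sum_{j\ne0,i}q_{ij}x_j^2$. The only contributions to $T'(x_i)$
come from products of two distinct monomials of $F$ in which, after
multiplication by $x_i$, all five exponents are odd. Hence
\begin{align*}
T'(x_0)&=(q_{12}q_{34}+q_{13}q_{24}+q_{14}q_{23})\,x_0^2
  =\Pf(\sfq)\,x_0^2,\\
T'(x_1)&=q_{34}g_2+q_{24}g_3+q_{23}g_4=\Pf(\sfq)\,x_1^2,
\end{align*}
and likewise for $x_2,x_3,x_4$. So $T(x_i)=\rho x_i^2$ for some
$\rho\in k^\times$ independent of $i$. Replacing each $x_i$ by
$\rho x_i$, we get $T(x_i)=x_i^2$. Then $\Car\psi(x_i)=\psi(x_i)$ by
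\eqref{eqn:cartier}, and $\Phi=\{m\mid T(m)=m^2\}$ is stable under
$\Gamma$.
\end{proof}

From now on the normal coordinates are scaled as in
Lemma~\ref{lem:cartier}, and we use $\psi$ to regard $\Phi$ as a
$\Gamma$-submodule of $M^\vee$. The dual $\Phi^\vee$ is an
$\FF_2$-structure on the vector space underlying $\PP^4_k$. The element
$x_0\in\Phi$ is $\Gamma$-invariant, and as $\Gamma$-sets
\begin{equation}\label{eqn:sigma}
\Sigma=\{\xi\in\Phi^\vee\mid x_0(\xi)=1\}.
\end{equation}

\begin{lemma}\label{lem:even}
The Jacobian $JQ$ is ordinary, and
$M/\langle\sigma\rangle\cong\Phi^\vee$ as $\Gamma$-modules. Under this
isomorphism, $\Sigma$ is the set of even points of
$M/\langle\sigma\rangle\subset JX[2]$.
\end{lemma}
\begin{proof}
Consider the surjection $M\to\Phi^\vee$. By Lemma~\ref{lem:galois}, the
orbits of $\Gamma$ on the non-zero vectors of $\Phi^\vee$ have sizes
$16$ and $15$. The class $\sigma$ is $\Gamma$-invariant, so it maps to
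zero. As $\sigma\ne0$ and $\dim M\le6$, we conclude that $\dim M=6$ and
that the kernel is $\langle\sigma\rangle$.

Thus $M$ is a maximal isotropic subspace for the Weil pairing, and the
restriction of $\pi$ to $M$ is linear. It is non-zero, since a quadratic
form vanishing on a maximal isotropic subspace has Arf invariant $0$. It
is $\Gamma$-invariant and kills $\sigma$, so it is a non-zero invariant
element of $\Phi$. The only such element is $x_0$, and
\eqref{eqn:sigma} completes the proof.
\end{proof}

Since $JQ$ is ordinary, the pairing $\Theta=\Theta_{JQ}$ is defined.

\begin{lemma}\label{lem:independent}
\begin{enumerate}
\item If $N',N''\subset M^\vee$ are non-zero subspaces such that
  $\Theta(N',N'')=0$, then $\dim N'+\dim N''\le4$.
\item The ten forms $\Theta(x_i,x_j)$ with $1\le i\le j\le4$ are
  linearly independent over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:theta}(3) and the description of $\ker\KS$ in
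Lemma~\ref{lem:quintic}. For (1), regard the elements of $N'$ and $N''$
as quadratic forms in $x,y,z$. Looking at leading monomials shows that
their products span a space of dimension at least
$\dim N'+\dim N''-1$. This space lies in $\ker\KS$, which has dimension
at most $3$.

For (2), direct substitution gives
\[
\psi(\partial_xF)=\partial_x\Delta,\qquad
\psi(\partial_yF)=\partial_y\Delta,\qquad
\psi(\partial_zF)=\partial_z\Delta,
\]
and shows that $\psi$ kills $\partial_uF=bv+d$ and $\partial_vF=bu+e$.
These two span the kernel of $\psi$ in degree $2$. To see this, suppose
that $\psi$ kills $h_0(u,v)+l_1u+l_2v+h_2$, where $l_1,l_2,h_2$ are
forms in $x,y,z$. Then $h_0(e,d)\equiv0$ modulo $b$, so $h_0=0$.
Dividing by $b$ gives $l_1e+l_2d+bh_2=0$. Hence $l_1$ and $l_2$ are
multiples of $b$, and they determine $h_2$.

A relation among the ten forms in (2) is a quadratic form $h$ in
$x_1,\dots,x_4$ with $\psi(h)\in\ker\KS$. By the above, $h$ is a
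combination of the partial derivatives of $F$. In normal coordinates
these are
\[
q_0x_0^2+\sum_{1\le i\le j\le4}q_{ij}x_ix_j
\qquad\text{and}\qquad
\sum_{j\ne0,i}q_{ij}(x_0x_j+x_j^2)\quad(1\le i\le4).
\]
Since $q_0\ne0$ and $\sfq$ is invertible, every non-trivial combination
involves $x_0$. Therefore $h=0$.
\end{proof}

\subsection{Abelian 4-folds}\label{subsec:fourfold}
Let $\delta\in M/\langle\sigma\rangle$ be the even point that
corresponds to the origin of $\Sigma=\FF_2^4$, and let $\nu\in M$ be a
lift of $\delta$. Let $N_5\subset M^\vee$ be the annihilator of $\nu$.
The annihilator of $\langle\sigma,\nu\rangle$ is
\[
N_4=\bigoplus_{i=1}^4\FF_2x_i\subset N_5.
\]
The pair $(X,\ell)$ is generic over $\QQ$, so Theorem~\ref{thm:donagi}
applies to it over $\Kbar$.

\begin{theorem}\label{thm:generic}
The ppav attached to $(X_{\Kbar},\delta)$ by Theorem~\ref{thm:donagi} is
the geometric generic fibre of an ordinary principally polarised abelian
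scheme $A$ over $R$ with $M(A)^\vee=N_4$. The moduli point of $A_k$ is
the generic point of $\cA_4$ over $\FF_2$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:independent}(1), the hypothesis of
Lemma~\ref{lem:prym} holds for $(Q,\nu)$. We obtain an ordinary
principally polarised abelian scheme $P$ over $R$, with geometric
generic fibre $P(Q_{\Kbar},\nu)$, such that
\[
M(P)=M/\langle\nu\rangle,\qquad \Theta_P=\Theta|_{N_5\times N_5}.
\]
The ppav $P_{\kbar}$ is indecomposable, by Lemmas~\ref{lem:theta}(2)
and~\ref{lem:independent}(1). Its field of moduli has transcendence
degree at least $10$, by Lemmas~\ref{lem:theta}(1)
and~\ref{lem:independent}(2). Hyperelliptic curves of genus $5$ depend
on $9$ moduli, also in characteristic $2$ \cite{PZ}. So $P_{\kbar}$ is
not a hyperelliptic Jacobian.

We deduce that $P$ is a Jacobian over $R$. The Torelli morphism
$\ucM_5\to\ucA_5$ is representable and quasi-finite. Over the open
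substack of indecomposable ppavs it is proper, by stable reduction
\cite{DM}, and hence finite. It is unramified at non-hyperelliptic
curves in every characteristic \cite[\S2]{OS}. Its pull-back along
$P\colon\Spec R\to\ucA_5$ is therefore a finite unramified $R$-scheme.
As $R$ is strictly henselian, this scheme is a disjoint union of closed
subschemes of $\Spec R$. Its generic fibre is non-empty by
Theorem~\ref{thm:donagi}, so it has a section. Thus $P\cong JC$ for a
smooth proper curve $C$ over $R$.

The image $\mu$ of $\sigma$ is a non-zero element of
$M(JC)=M/\langle\nu\rangle$, with annihilator $N_4$. By
Lemma~\ref{lem:independent}(1) again, Lemma~\ref{lem:prym} applies to
$(C,\mu)$. It gives the abelian scheme $A$, with $M(A)^\vee=N_4$ and
$\Theta_A=\Theta|_{N_4\times N_4}$. By Lemmas~\ref{lem:theta}(1)
and~\ref{lem:independent}(2), the field of moduli of $A_k$ has
transcendence degree at least $10=\dim\cA_4$.
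\end{proof}

\subsection*{Proof of Theorem \ref{thm:igusa}}
Let $L\subset K$ be the field of moduli of $A_K$. By
Theorem~\ref{thm:donagi} it is also the field of moduli of
$(X_K,\delta)$. So $L\cong\QQ(\cA_4)$ is a finite extension of
$\QQ(\cC)$, and an element of $\Gamma$ acts trivially on $L$ if and only
if it fixes $\delta$. By Theorem~\ref{thm:generic} we have local
inclusions of discrete valuation rings
\[
\cO_{\cC}\subset\cO_{\cA}=R\cap L\subset R.
\]
Let $\lambda\subset k$ be the residue field of $\cO_{\cA}$, so that
$\lambda\cong\FF_2(\cA_4)$.

The extension $\lambda/\kappa$ is finite, and it is separable by
Lemma~\ref{lem:galois}. Both rings have uniformiser $2$, so $\cO_{\cA}$
is unramified over $\cO_{\cC}$. Two local $\cO_{\cC}$-homomorphisms
$\cO_{\cA}\to R$ that agree on residue fields are therefore equal. It
follows that an element of $\Gamma$ acts trivially on $\lambda$ if and
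only if it acts trivially on $L$, that is, if and only if it fixes
$\delta$. By Lemma~\ref{lem:even}, this means that it fixes the origin
of $\Sigma$. Lemmas~\ref{lem:galois} and~\ref{lem:normal}(3) now give
\begin{equation}\label{eqn:field}
\FF_2(\cA_4)\cong\lambda=\FF_2(w)^H\cong\FF_2(\Quad)^H.
\end{equation}

It remains to identify the cover. Since $-1$ acts trivially on
$2$-torsion, the group $\Gal(\kappa^{\sep}/\lambda)$ acts on
$A[2]^{\et}=N_4$. This representation $r_1$ defines the cover
$\Ig_4\to\cA_4$ at the generic point. The same group acts on
$N_4\subset\Phi$ through the normal coordinates. This representation
$r_2$ has image $H$ and defines the cover $\Quad\to\Quad/H$. The
isomorphisms \eqref{eqn:mumford} are canonical, so $r_1$ and $r_2$ agree
on the image of the stabiliser of $\nu$ in $\Gamma$. That image has
index at most $2$, since $\delta$ has two lifts. It is therefore normal,
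and it maps onto the simple group $H$. Hence $r_2(\gamma)^{-1}r_1(\gamma)$
is central in $H$ for every $\gamma$, and so $r_1=r_2$. \qed

\subsection*{Proof of Theorem \ref{thm:rational}}
We use a standard form of the no-name lemma. Let $V\to V'$ be a
surjection of representations of a finite group, with kernel of
dimension $n$ and with $V'$ faithful. Then the quotient of $V$ is
birational to the product of $\AA^n$ and the quotient of $V'$. Indeed,
the affine-linear functions on the generic fibre of $V\to V'$ form a
semilinear representation over the function field of $V'$. By Galois
descent it has an invariant basis, which may be chosen to contain the
constant $1$.

Taking the polar form is an $H$-equivariant surjection
$\Quad\to\Alt$ onto the $6$-dimensional space of alternating forms. The
simple group $H$ acts faithfully on $\Alt$ and on its standard
representation $\AA^4$. Three applications of the lemma give birational
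equivalences over $\FF_2$
\[
\Quad/H\ \sim\ (\Alt/H)\times\AA^4\ \sim\ (\Alt\oplus\AA^4)/H\ \sim\
(\AA^4/H)\times\AA^6.
\]
By Dickson's theorem \cite{Dic}, the invariants of $H$ on its standard
representation form a polynomial ring over $\FF_2$. So $\Quad/H$ is
rational, and hence so is $\cA_4$ by \eqref{eqn:field}. \qed

\section{Weak approximation}\label{sec:WA}

To prescribe reductions we must pass from points of the coarse space to
abelian varieties, and control their quadratic twists. We follow the
argument given for threefolds over number fields in \cite[\S4]{LS}. It
requires the generic ppav to have a model over its field of moduli. In
characteristic zero this fails in even dimension \cite{Shi}, but in
characteristic two there is no obstruction.

\begin{lemma}\label{lem:neutral}
Over $\FF_2$, the stack $\ucA_4$ has a dense open substack isomorphic to
$U\times B(\ZZ/2\ZZ)$, where $U\subset\AA^{10}$ is open.
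\end{lemma}
\begin{proof}
By \S\ref{subsec:generic} and Theorem~\ref{thm:rational}, a dense open
substack of $\ucA_4$ is a $\ZZ/2\ZZ$-gerbe over an affine open
$U\subset\AA^{10}$. Its class lies in $\HH^2_{\et}(U,\ZZ/2\ZZ)$. This
group vanishes by the Artin--Schreier sequence, since $U$ is affine.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:reductions}}
Let $\ucU\subset\ucA_4$ be the substack of Lemma~\ref{lem:neutral}, and
put $Y=U\times\AA^1$. The Artin--Schreier cover of $\AA^1$ defines a
smooth morphism $Y\to\ucU$. Every point of $\ucU$ over a field lifts to
a point of $Y$ over the same field.

Fix $\fp\in S$, with completion $E_\fp$ and ring of integers $\cO_\fp$.
By \cite[Thm.~6.3]{LM-B} there is a smooth morphism $Z\to\ucA_4$ from a
connected $\FF_2$-scheme of finite type, and a point of $Z(\FF_\fp)$
lying over $A_\fp$. The scheme $Z$ is smooth. By Hensel's lemma, the
$\cO_\fp$-points of $Z$ that reduce to the chosen point form a non-empty
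open subset $O\subset Z(E_\fp)$. It is Zariski dense in $Z$, so it meets
the preimage of $\ucU$.

The preimage of $O$ in the $E_\fp$-points of the scheme
$Z\times_{\ucA_4}Y$ is therefore open and non-empty. That scheme is
smooth over $Y$, so the image $O_\fp\subset Y(E_\fp)$ of this preimage
is also open and non-empty. By construction, the ppav attached to any
point of $O_\fp$ has good reduction isomorphic to $A_\fp$.

Finally $Y$ is open in $\AA^{11}$, so weak approximation in $E$ gives a
point of $Y(E)$ lying in $O_\fp$ for every $\fp\in S$. The corresponding
ppav over $E$ has the required reductions. \qed

\begin{thebibliography}{Mum2}

\bibitem[AK]{AK}
A. Altman \& S. Kleiman, Foundations of the theory of Fano schemes.
\textit{Compositio Math.} \textbf{34} (1977), 3--47.

\bibitem[Ben]{Ben}
O. Benoist, S\'eparation et propri\'et\'e de Deligne--Mumford des champs
de modules d'intersections compl\`etes lisses.
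\textit{J. Lond. Math. Soc.} \textbf{87} (2013), 138--156.

\bibitem[BLR]{BLR}
S. Bosch, W. L\"utkebohmert \& M. Raynaud, \textit{N\'eron models}.
Ergeb. Math. Grenzgeb. \textbf{21}, Springer-Verlag, Berlin, 1990.

\bibitem[Ciu]{Ciu}
T. Ciurca, Prym varieties and cubic threefolds over $\ZZ$.
\texttt{arXiv:2409.15580}.

\bibitem[Cle]{Cle}
H. Clemens, Double solids. \textit{Adv. Math.} \textbf{47} (1983),
107--230.

\bibitem[DM]{DM}
P. Deligne \& D. Mumford, The irreducibility of the space of curves of
given genus. \textit{Publ. Math. IH\'ES} \textbf{36} (1969), 75--109.

\bibitem[Dic]{Dic}
L.E. Dickson, A fundamental system of invariants of the general modular
linear group with a solution of the form problem.
\textit{Trans. Amer. Math. Soc.} \textbf{12} (1911), 75--98.

\bibitem[Don]{Don}
R. Donagi, The fibers of the Prym map. \textit{Curves, Jacobians, and
abelian varieties}, 55--125, Contemp. Math. \textbf{136}, Amer. Math.
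Soc., Providence, RI, 1992.

\bibitem[FC]{FC}
G. Faltings \& C.-L. Chai, \textit{Degeneration of abelian varieties}.
Ergeb. Math. Grenzgeb. \textbf{22}, Springer-Verlag, Berlin, 1990.

\bibitem[HS]{HS}
K. Hulek \& G.K. Sankaran, The geometry of Siegel modular varieties.
\textit{Adv. Stud. Pure Math.} \textbf{35} (2002), 89--156.

\bibitem[Igu]{Igu}
J.-I. Igusa, Arithmetic variety of moduli for genus two.
\textit{Ann. Math.} \textbf{72} (1960), 612--649.

\bibitem[Kats]{Kats}
P. Katsylo, Rationality of the moduli variety of curves of genus $3$.
\textit{Comment. Math. Helv.} \textbf{71} (1996), 507--524.

\bibitem[Katz]{Katz}
N. Katz, Serre--Tate local moduli. \textit{Surfaces alg\'ebriques},
138--202, Lecture Notes in Math. \textbf{868}, Springer, Berlin, 1981.

\bibitem[KTY]{KTY}
T. Kawakami, T. Takamatsu \& S. Yoshikawa, Fedder type criteria for
quasi-$F$-splitting. \texttt{arXiv:2204.10076}.

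\bibitem[LM-B]{LM-B}
G. Laumon \& L. Moret-Bailly, \textit{Champs alg\'ebriques}.
Ergeb. Math. Grenzgeb. \textbf{39}, Springer-Verlag, Berlin, 2000.

\bibitem[LS]{LS}
D. Loughran \& G. Sankaran, Rationality and arithmetic of the moduli of
abelian varieties. \texttt{arXiv:2310.01244}.

\bibitem[Mil]{Mil}
J.S. Milne, \textit{\'Etale cohomology}. Princeton University Press,
Princeton, NJ, 1980.

\bibitem[MR]{MR}
J. M\"uller \& C. Ritzenthaler, On the ring of invariants of ordinary
quartic curves in characteristic $2$. \textit{J. Algebra} \textbf{303}
(2006), 530--542.

\bibitem[Mum1]{Mum1}
D. Mumford, Theta characteristics of an algebraic curve.
\textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{4} (1971), 181--192.

\bibitem[Mum2]{Mum2}
D. Mumford, Prym varieties I. \textit{Contributions to analysis},
325--350, Academic Press, New York, 1974.

\bibitem[NR]{NR}
E. Nart \& C. Ritzenthaler, Non-hyperelliptic curves of genus three over
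finite fields of characteristic two. \textit{J. Number Theory}
\textbf{116} (2006), 443--473.

\bibitem[OS]{OS}
F. Oort \& J. Steenbrink, The local Torelli problem for algebraic
curves. \textit{Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers},
157--204, Sijthoff \& Noordhoff, Alphen aan den Rijn, 1980.

\bibitem[Poo1]{Poo1}
B. Poonen, Varieties without extra automorphisms. I. Curves.
\textit{Math. Res. Lett.} \textbf{7} (2000), 67--76.

\bibitem[Poo2]{Poo2}
B. Poonen, Varieties without extra automorphisms. III. Hypersurfaces.
\textit{Finite Fields Appl.} \textbf{11} (2005), 230--268.

\bibitem[PZ]{PZ}
R. Pries \& H.J. Zhu, The $p$-rank stratification of Artin--Schreier
curves. \textit{Ann. Inst. Fourier} \textbf{62} (2012), 707--726.

\bibitem[Ser]{Ser}
J.-P. Serre, Sur la topologie des vari\'et\'es alg\'ebriques en
caract\'eristique $p$. \textit{Symposium internacional de topolog\'ia
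algebraica}, 24--53, UNAM and UNESCO, Mexico City, 1958.

\bibitem[Shi]{Shi}
G. Shimura, On the field of rationality for an abelian variety.
\textit{Nagoya Math. J.} \textbf{45} (1972), 167--178.

\bibitem[SV]{SV}
K.-O. St\"ohr \& J.F. Voloch, A formula for the Cartier operator on
plane algebraic curves. \textit{J. Reine Angew. Math.} \textbf{377}
(1987), 49--64.

\bibitem[TO]{TO}
J. Tate \& F. Oort, Group schemes of prime order.
\textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{3} (1970), 1--21.

\bibitem[Wal]{Wal}
C.T.C. Wall, Quartic curves in characteristic $2$.
\textit{Math. Proc. Cambridge Philos. Soc.} \textbf{117} (1995),
393--414.

\end{thebibliography}
\end{document}
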